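\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sp}{\mathbb{S}^{d-1}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\lea}{\lessapprox}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Lattice points in almost every translate]{Weighted decoupling and lattice points in almost every translate of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We use a weighted decoupling estimate for cones to count the points of almost every translate of $\Z^d$ in all dilates of a convex body. For $C^2$ bodies of positive curvature, we show that the best exponent for the error is $3/5$ in dimension 2 and $6/5$ in dimension 3. In particular, the Gauss circle problem has exponent at most $3/5$ for almost every center.
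\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq 2$ and let $\Omega\subset\R^d$ be a convex body with the origin in its interior. We say that $\Omega$ is of class $C^k_+$ if its boundary is $C^k$ and has positive Gaussian curvature. For $x\in\T^d=\R^d/\Z^d$ and $t>0$, the lattice point discrepancy is
\[ D(x,t)=\#\big((x+\Z^d)\cap t\Omega\big)-t^d|\Omega|. \]
We study the following problem: for which $\theta$ is $D(x,t)=O(t^\theta)$ as $t\to\infty$, for almost every $x$?

For bounds valid at every $x$, the theory is classical. In the plane, van der Corput \cite{vdC} obtained the exponent $2/3$ for bodies of class $C^2_+$, and a construction of Jarn\'ik \cite{Jar} shows that this is the limit for that class. For smooth bodies, Hlawka \cite{Hl} obtained $\frac{d(d-1)}{d+1}$. This was lowered to any exponent above $\frac{131}{208}=0.6298\cdots$ for $d=2$ by Huxley \cite{Hux}, and to $\frac{231}{158}$ for $d=3$ by Guo \cite{Guo}. For the disc and the three dimensional ball with $x=0$, Li and Yang \cite{LY} and Heath-Brown \cite{HB} reached $0.6289\cdots$ and $\frac{21}{16}$, respectively. For the disc, any exponent above $1/2$ is expected.

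The study of random translates goes back to Kendall \cite{Ken}. For smooth bodies, the $L^2(\T^d)$ norm of $D(\cdot,t)$ is $O(t^{\frac{d-1}{2}})$. Hence every exponent above $\frac{d-1}2$ is admissible for almost every $x$ if $t$ runs through a fixed sparse sequence. See \cite{Hux4,CGG} for higher moments. When all $t$ are allowed, Plancherel and the Sobolev embedding in $t$ give only $\frac d2+\eps$. For $d=2,3$, we know of no earlier almost everywhere bound better than those valid for all $x$. We solve the problem for the class $C^2_+$ in these two dimensions. Let
\[ \theta_d=\frac d2-\frac{d}{d^2+1},\qquad\text{so that}\quad \theta_2=\frac35,\quad \theta_3=\frac65 . \]

\begin{theorem}\label{thm:upper}
Let $d\in\{2,3\}$ and let $\Omega$ be of class $C^2_+$. For any $\eps>0$ and $T\geq 1$,
\begin{equation}\label{eqn:max}
\int_{\T^d}\sup_{T\leq t\leq 2T}|D(x,t)|\,dx\leq C_{\Omega,\eps}T^{\theta_d+\eps}.
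\end{equation}
Consequently, $D(x,t)=O(t^{\theta_d+\eps})$ as $t\to\infty$ for almost every $x$.
\end{theorem}

The last assertion follows from \eqref{eqn:max} and the Borel--Cantelli lemma. The exponents cannot be lowered.

\begin{theorem}\label{thm:lower}
For every $d\geq2$, there is a body $\Omega$ of class $C^2_+$ such that
\[ \limsup_{t\to\infty}\frac{|D(x,t)|\log t}{t^{\theta_d}}=\infty\qquad\text{for every } x\in\T^d. \]
\end{theorem}

Thus Kendall's exponent does not survive the passage to all $t$, and $3/5$ plays the role for almost every translate that $2/3$ plays for all translates. For balls, Theorem \ref{thm:upper} gives the following.

\begin{coro}
For almost every $x\in\R^2$, the disc with center $x$ and radius $t$ contains $\pi t^2+O(t^{\frac35+\eps})$ points of $\Z^2$. For almost every $x\in\R^3$, the ball with center $x$ and radius $t$ contains $\frac43\pi t^3+O(t^{\frac65+\eps})$ points of $\Z^3$.
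\end{coro}

In higher dimensions we improve on the exponent $d/2$ for smooth bodies.

\begin{theorem}\label{thm:smooth}
Let $d\geq4$ and let $\Omega$ be of class $C^\infty_+$. Then the conclusions of Theorem \ref{thm:upper} hold.
\end{theorem}

We do not claim that $\theta_d$ is optimal for balls or for smooth bodies, and we do not determine the optimal exponent for the class $C^2_+$ when $d\geq 4$.

The upper bounds rest on a weighted decoupling estimate, which we now describe. Let $\Omega$ be of class $C^2_+$ and let $h(\xi)=\sup_{y\in\Omega}\xi\cdot y$ be its support function. Then $h$ is $C^2$ away from the origin, and $D^2h(u)$ is positive definite on $u^\perp$ for $u\in\Sp$. Moreover, $\nabla h(u)$ is the point of $\partial\Omega$ with outer normal $u$ (see \cite[\S2.5]{Sch}). Fix a constant $C$. Let $K\geq1$, $0<\sigma\leq C$, and let $\Theta\subset\Sp$ be $\sigma^{1/2}$-separated. To each $u\in\Theta$ we attach the piece of a thickened cone
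\[ \Gamma_u=\Big\{(\xi,\omega): \tfrac KC\leq|\xi|\leq CK,\ \big|\tfrac{\xi}{|\xi|}-u\big|\leq C\sigma^{\frac12},\ |\omega+h(\xi)|\leq CK\sigma\Big\} \]
and the norm on $\R^{d+1}$ whose unit ball is the dual plank,
\[ \|(y,t)\|_u=K|u\cdot y-th(u)|+K\sigma^{\frac12}|y-t\nabla h(u)|+K\sigma|t|. \]
Throughout, $p=\frac{2(d+1)}{d-1}$. Suppose that $F_u\in L^p(\T^d\times\R)$ has Fourier support in $\Gamma_u$. Suppose also that $m_u>0$ are functions on $\T^d\times\R$ which, for a fixed $M$, obey
\begin{equation}\label{eqn:slow}
m_u(z+z')\leq(1+\|z'\|_u)^M m_u(z).
\end{equation}
We write $F=\sum_uF_u$ and $m=\sum_um_u$.

\begin{theorem}\label{thm:dec}
For $1\leq q\leq p$, $\eps>0$ and any measurable $Y\subset\T^d\times\R$,
\[ \|F\|_{L^q(Y)}\leq C_\eps\sigma^{-\eps}\,|Y|^{\frac1q-\frac1p}\big(\sup_Y m\big)^{\frac12-\frac1p}\Big(\sum_{u}\int|F_u|^pm_u^{1-\frac p2}\Big)^{\frac1p}. \]
\end{theorem}

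Constant weights $m_u=\|F_u\|_p^2$ give the $\ell^2$-decoupling inequality of Bourgain and Demeter \cite{BD}. If $m_u$ is a smoothed indicator function of the wave packets of $F_u$, then $m$ counts the packets through a point. Theorem \ref{thm:dec} is therefore a version for $C^2$ cones of the refined and weighted decoupling estimates of \cite{GIOW,Har,DORZ,Kim,Kim2}. We include a proof because we need it at this regularity.

Our strategy resembles that in the work of Gan and Wu \cite{GW} and Kim \cite{Kim} on the maximal Bochner--Riesz operator. After a supremum over radii is linearized, the waves are integrated only over a set $Y$ of small density. One then applies a decoupling estimate that sees the size of $Y$ and, as in \cite{Kim}, the number of wave packets that meet there. In our problem $Y$ is a neighborhood of a graph $t=t(x)$, and the wave packets correspond to lattice points near $t\partial\Omega$. The broad-narrow analysis of those papers is not needed. Constant weights suffice for $d=2,3$, while variable weights are used for the high frequencies in Theorem \ref{thm:smooth}.

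For Theorem \ref{thm:lower}, we exploit the flexibility of $C^2$ boundaries, as Jarn\'ik did, to make the Fourier modes of $D$ interfere constructively along an arithmetic progression of radii. The point of interference moves through the whole torus, as in the examples of Luc\`a and Rogers \cite{LR} for the Schr\"odinger equation.

Section \ref{sec:dec} contains the proof of Theorem \ref{thm:dec}. Theorems \ref{thm:upper} and \ref{thm:smooth} are proved in Section \ref{sec:upper}, and Theorem \ref{thm:lower} in Section \ref{sec:lower}. We write $e(s)=e^{2\pi is}$ and $\widehat f(\xi)=\int f(y)e(-\xi\cdot y)dy$. Implicit constants in $\les$ may depend on $\Omega$, and $A\lea B$ means that $A\leq C_\eps T^\eps B$ for every $\eps>0$.

\section{Decoupling with weights: Proof of Theorem \ref{thm:dec}}\label{sec:dec}
By H\"older's inequality, Theorem \ref{thm:dec} is a consequence of the following.

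\begin{prop}\label{prop:dec}
For every $\eps>0$,
\[ \int|F|^pm^{1-\frac p2}\leq C_\eps\sigma^{-\eps}\sum_u\int|F_u|^pm_u^{1-\frac p2}. \]
\end{prop}

The input is decoupling for the paraboloid in $\R^d$.

\begin{theorem}[\cite{BD}]\label{thm:BD}
Let $Q$ be a quadratic form on $\R^{d-1}$ with eigenvalues $\sim1$, and let $\zeta_j$ be $A^{-1}$-separated points with $|\zeta_j|\les1$. Suppose that $f_j\in L^p(\R^d)$ has Fourier support in $\{(\zeta,\nu):|\zeta-\zeta_j|\les A^{-1},\ |\nu-Q(\zeta)|\les A^{-2}\}$. Then
\[ \Big\|\sum_j f_j\Big\|_p^2\leq C_\eps A^\eps\sum_j\|f_j\|_p^2. \]
\end{theorem}

By Fubini and Minkowski, the same holds on $\R^{d+1}$ with no condition on the extra frequency variable. We apply it repeatedly, approximating the cone by cylinders as in \cite{PS,BD}.

\subsection{Reductions}
Let $A$ be a large integer, to be chosen depending on $\eps$. Each of the next three reductions costs a factor $O_A(1)$, and is made only once.

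First, replace $m_u(z)$ by $\sup_{z'}m_u(z+z')(1+A^{-2}\|z'\|_u)^{-M}$, which lies between $m_u(z)$ and $A^{2M}m_u(z)$. We may then assume that
\begin{equation}\label{eqn:slowA}
m_u(z+z')\leq(1+A^{-2}\|z'\|_u)^Mm_u(z).
\end{equation}

Second, let $\varphi_0=\varphi_0(A)$ be small. We may assume that $\sigma^{1/2}\leq\varphi_0$, since otherwise $\#\Theta=O_A(1)$. Discarding some of the $m_u$ only increases $m^{1-p/2}$, so we may split $\Theta$ into small caps. In suitable orthonormal coordinates $\xi=(\xi',\xi_d)$, all the points $a_u=u'/u_d$ then lie in the cube of side $\varphi_0$ centered at $0\in\R^{d-1}$.

Third, by a smooth partition of unity in $\xi_d$, we may assume that
\[ \rho\leq\xi_d\leq(1+A^{-2})\rho \]
on the Fourier support of every $F_u$, for some $\rho\sim K$. These multipliers are bounded on $L^p(m_u^{1-p/2})$ because $\|(y,0)\|_u\les K|y|$.

Divide the cube into nested cubes $\tau$ of side $\varphi_0A^{-j}$, $j\geq0$, and keep those containing some $a_u$. Set
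\[ F_\tau=\sum_{a_u\in\tau}F_u,\qquad m_\tau=\sum_{a_u\in\tau}m_u,\qquad I_\tau=\int|F_\tau|^pm_\tau^{1-\frac p2}. \]

\subsection{The inductive step}
In this subsection, implicit constants do not depend on $A$.

\begin{lemma}\label{lem:step}
Let $\tau$ have side $\varphi\geq A\sigma^{1/2}$, and let $\tau'$ range over its children. Then $I_\tau\leq C_\eps A^\eps\sum_{\tau'}I_{\tau'}$, with $C_\eps$ independent of $A$.
\end{lemma}

\begin{proof}
Let $a$ be the center of $\tau$ and $\eta(b)=h(b,1)$. We use the linear frequency coordinates
\[ \zeta=\frac{\xi'-a\xi_d}{\rho\varphi},\qquad \nu=-\frac{\omega+\nabla h(a,1)\cdot\xi}{\rho\varphi^2},\qquad \frac{\xi_d}{\rho}. \]
On the Fourier support of $F_{\tau'}$, the variable $\zeta$ is within $O(A^{-1})$ of $(a'-a)/\varphi$, where $a'$ is the center of $\tau'$. With $b=\xi'/\xi_d-a=O(\varphi)$, homogeneity gives
\[ h(\xi)-\nabla h(a,1)\cdot\xi=\xi_d\big(\eta(a+b)-\eta(a)-\nabla\eta(a)\cdot b\big). \]
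We choose $\varphi_0$ so small that $D^2\eta$ varies by at most $A^{-2}$ over distances $O(\varphi_0)$. Since $\xi_d/\rho=1+O(A^{-2})$ and $\sigma/\varphi^2\leq A^{-2}$, it follows that
\[ \nu=\tfrac12\,\zeta\cdot D^2\eta(a)\zeta+O(A^{-2}) \]
on the Fourier support of $F_\tau$.

For $z=(y,t)$, put $y_*=y-t\nabla h(a,1)$. The dual physical coordinates are
\[ \Lambda z=\big(\rho\varphi\,y_*',\ -\rho\varphi^2t,\ \rho\,(a,1)\cdot y_*\big). \]
If $a_u\in\tau$, then $|\nabla h(u)-\nabla h(a,1)|\les\varphi$ and $|h(u)-u\cdot\nabla h(a,1)|\les\varphi^2$. Moreover, $u\cdot y_*=u_d\big((a,1)\cdot y_*+(a_u-a)\cdot y_*'\big)$. Therefore
\begin{equation}\label{eqn:norms}
\|z\|_u\les|\Lambda z|\qquad\text{whenever } a_u\in\tau.
\end{equation}

Fix a nonzero Schwartz function $\psi_0$ on $\R^{d+1}$ with Fourier support in the unit ball. Let $\psi(z)=c\,\psi_0(A^{-2}\Lambda z)$, where $c$ is chosen so that $\|\psi\|_p=1$. Define
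\[ B_\tau(z)=\|F_\tau(z+\cdot)\psi\|_{L^p(\R^{d+1})},\qquad B_{\tau'}(z)=\|F_{\tau'}(z+\cdot)\psi\|_{L^p(\R^{d+1})}. \]
Multiplication by $\psi$ moves $\zeta$ and $\nu$ by at most $A^{-2}$. By Theorem \ref{thm:BD} and H\"older's inequality, at each point $z$,
\[ B_\tau^2\leq C_\eps A^{\frac{2\eps}p}\sum_{\tau'}B_{\tau'}^2\leq C_\eps A^{\frac{2\eps}p}\Big(\sum_{\tau'}B_{\tau'}^pm_{\tau'}^{1-\frac p2}\Big)^{\frac2p}m_\tau^{1-\frac2p}. \]
That is,
\begin{equation}\label{eqn:pointwise}
B_\tau^p\,m_\tau^{1-\frac p2}\leq C_\eps A^\eps\sum_{\tau'}B_{\tau'}^p\,m_{\tau'}^{1-\frac p2}.
\end{equation}
By \eqref{eqn:slowA} and \eqref{eqn:norms}, we have $w*|\psi|^p\sim w$ for $w=m_\tau^{1-p/2}$ and for $w=m_{\tau'}^{1-p/2}$. Integrating \eqref{eqn:pointwise} over $\T^d\times\R$ and using Fubini proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dec}]
Choose $A$ so large that the constant of Lemma \ref{lem:step} satisfies $C_\eps\leq A^\eps$. Iterate the lemma until the side length falls below $A\sigma^{1/2}$. This takes at most $\log(\sigma^{-1/2})/\log A$ steps, each costing $A^{2\eps}$, so the total loss is at most $\sigma^{-\eps}$. Each final cube contains $O_A(1)$ points $a_u$, and the triangle inequality completes the proof.
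\end{proof}

\section{Almost every translate: Proof of Theorems \ref{thm:upper} and \ref{thm:smooth}}\label{sec:upper}
We may assume that $T$ is large. Let $I=[T/2,3T]$, and fix a Schwartz function $\chi$ such that $|\chi|\geq1$ on $[1/2,3]$ and $\widehat\chi$ is supported in $[-1,1]$. Two frequency scales will matter:
\[ K_0=T^{\frac{d-1}{d^2+1}},\qquad K_1=T^{\frac{d^2-1}{d^2+1}}. \]
A computation shows that
\begin{equation}\label{eqn:numerology}
T^{\theta_d-\frac{d-1}2}=K_0^{\frac{d-1}2}=T^{\frac1p}K_0^{-\frac1{d+1}}=K_1^{\frac1p}.
\end{equation}

\subsection{Linearization}
\begin{lemma}\label{lem:lin}
In the setting of Theorem \ref{thm:dec},
\[ \int_{\T^d}\sup_{t\in I}|F(x,t)|\,dx\leq C_\eps\sigma^{-\eps}K^{\frac1p}\big(\sup_{\T^d\times I}m\big)^{\frac12-\frac1p}\Big(\sum_u\int|F_u|^pm_u^{1-\frac p2}\Big)^{\frac1p}. \]
\end{lemma}

\begin{proof}
Let $t:\T^d\to I$ be measurable, and put $Y_j=\{(x,t):|t-t(x)|\leq2^j/K\}$. The function $F(x,\cdot)$ has frequencies $O(K)$. Hence, for any $N$,
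\[ \int_{\T^d}|F(x,t(x))|\,dx\les_N K\sum_{j\geq0}2^{-jN}\|F\|_{L^1(Y_j)}. \]
We have $|Y_j|=2^{j+1}/K$. Since $\|(0,s)\|_u\les K|s|$, \eqref{eqn:slow} gives $\sup_{Y_j}m\les2^{jM}\sup_{\T^d\times I}m$. Now apply Theorem \ref{thm:dec} with $q=1$.
\end{proof}

To use the lemma with constant weights, we need to count lattice points in narrow sectors.

\begin{lemma}\label{lem:pairs}
Consider pairs $k,k'\in\Z^d$ with $|k|\sim|k'|\sim K$. There are $O(K^d\log2K)$ pairs with the same direction, and $O(K^{2d}\varphi^{d-1})$ pairs with $0<\big|\frac k{|k|}-\frac{k'}{|k'|}\big|\leq\varphi$.
\end{lemma}

\begin{proof}
The first number is $\les\sum_k\gcd(k)\les\sum_{g\les K}g(K/g)^d$. For the second, we may assume that $\varphi$ is small and, after permuting coordinates, that $|k_1|\sim|k_1'|\sim K$. Fix $k_1,k_1'$ and let $g$ be their greatest common divisor. The integers $k_1k_i'-k_1'k_i$, $2\leq i\leq d$, are multiples of $g$ of size $O(K^2\varphi)$, and they are not all zero. Thus $g\les K^2\varphi$, and each of these integers takes $O(K^2\varphi/g)$ values. Each value arises from $O(g)$ pairs $(k_i,k_i')$. The total is $O(K^2(K^2\varphi)^{d-1})$.
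\end{proof}

\begin{prop}\label{prop:low}
Let $1\leq K\leq T^d$, $L\geq1$ and $\sigma=L/(TK)\les1$. Let
\[ F(x,t)=\sum_{k\in\Z^d,\ |k|\sim K}c_k(t)e(k\cdot x), \]
where $\widehat{c_k}$ is supported in $\{|\omega+h(k)|\les K\sigma\}$ and
\begin{equation}\label{eqn:coef}
\|c_k\|_\infty+(L/T)^{\frac1p}\|c_k\|_{L^p(\R)}\les T^{\frac{d-1}2}K^{-\frac{d+1}2}.
\end{equation}
Then
\[ \int_{\T^d}\sup_{t\in I}|F(x,t)|\,dx\lea T^{\theta_d}(1+K/K_1)^{\frac1p}. \]
\end{prop}

\begin{proof}
If $K\leq K_0$, then $|F|\les(TK)^{\frac{d-1}2}\leq T^{\theta_d}$ by \eqref{eqn:numerology}.

Let $K\geq K_0$, and let $\Theta$ be a maximal $\sigma^{1/2}$-separated set. Assign each $k$ to a point $u\in\Theta$ nearest to $k/|k|$. Let $N_u$ be the number of $k$ assigned to $u$, and let $F_u$ be the corresponding part of $F$. By the Hausdorff--Young inequality in $x$ and Minkowski's inequality,
\[ \|F_u\|_p\leq N_u^{1-\frac1p}\max_k\|c_k\|_p. \]
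By H\"older's inequality and Lemma \ref{lem:pairs},
\[ \sum_uN_u^{2-\frac2p}\leq\Big(\sum_uN_u\Big)^{\frac2p}\Big(\sum_uN_u^2\Big)^{1-\frac2p}\lea K^d\big(1+K^{\frac d{d+1}}\sigma^{\frac1p}\big)^2. \]
We apply Lemma \ref{lem:lin} with $m_u=\|F_u\|_p^2$, omitting the terms with $F_u=0$. This gives
\begin{align*}
\int_{\T^d}\sup_{t\in I}|F|\,dx&\lea K^{\frac1p}\Big(\sum_u\|F_u\|_p^2\Big)^{\frac12}
\lea\Big(\frac{TK}L\Big)^{\frac1p}T^{\frac{d-1}2}K^{-\frac12}\big(1+K^{\frac d{d+1}}\sigma^{\frac1p}\big)\\
&\leq T^{\frac{d-1}2}\big(T^{\frac1p}K^{-\frac1{d+1}}+K^{\frac1p}\big).
\end{align*}
The claim follows from \eqref{eqn:numerology}.
\end{proof}

\subsection{Decompositions}
Let $\phi\geq0$ be a smooth radial function of integral one supported in the unit ball. Let $\delta=T^{\theta_d-d+1}$ and $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$. By convexity,
\[ 1_{(t-C\delta)\Omega}*\phi_\delta\leq1_{t\Omega}\leq1_{(t+C\delta)\Omega}*\phi_\delta \]
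for a constant $C=C(\Omega)$. Poisson summation therefore gives
\[ \sup_{T\leq t\leq2T}|D(x,t)|\les T^{\theta_d}+\sup_{t\in I}\Big|\sum_{k\neq0}\widehat\phi(\delta k)\,t^d\,\widehat{1_\Omega}(tk)e(k\cdot x)\Big|. \]
The terms with $|k|\geq T^\eps\delta^{-1}$ contribute $O_\eps(1)$. By a dyadic partition of unity, \eqref{eqn:max} reduces to the estimate
\begin{equation}\label{eqn:goal}
\int_{\T^d}\sup_{t\in I}|D_K(x,t)|\,dx\lea T^{\theta_d+\eps},\qquad1\leq K\leq T^\eps\delta^{-1},
\end{equation}
for small $\eps>0$, where
\[ D_K(x,t)=\sum_kb(k/K)\,t^d\,\widehat{1_\Omega}(tk)e(k\cdot x). \]
Here $b$ is real, even and supported in $\{|\xi|\sim1\}$, and its derivatives are bounded uniformly in $K$ and $T$. Note that $\delta^{-1}\leq K_1$ for $d=2,3$: the exponents are $\frac25<\frac35$ and $\frac45=\frac45$.

\subsection{Proof of Theorem \ref{thm:upper}}
The usual asymptotic expansion of $\widehat{1_\Omega}$ is not available for $C^2$ boundaries, so we work with sections. For $u\in\Sp$, let $A_u(s)$ be the $(d-1)$-dimensional measure of $\Omega\cap\{y\cdot u=s\}$. Then $\widehat{1_\Omega}(\lambda u)=\widehat{A_u}(\lambda)$.

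\begin{lemma}\label{lem:slice}
The function $A_u$ is $C^2$ on $(-h(-u),h(u))$. If $s$ is at distance $\sigma$ from the nearer endpoint, then $|A_u^{(j)}(s)|\les\sigma^{\frac{d-1}2-j}$ for $j=0,1,2$, uniformly in $u$.
\end{lemma}

\begin{proof}
If $\sigma\ges1$, the hyperplane is uniformly transversal to $\partial\Omega$, and the implicit function theorem applies. For small $\sigma$, write $\partial\Omega$ near the extreme point as the graph of a $C^2$ function $g$ with $g(0)=0$, $\nabla g(0)=0$ and Hessian comparable to the identity. The section has measure $\frac1{d-1}\int_{\mathbb S^{d-2}}r(v,\sigma)^{d-1}dv$, where $g(rv)=\sigma$. The claim follows from
\[ r\sim\sigma^{\frac12},\qquad\partial_\sigma r=\frac1{\partial_rg}\sim\sigma^{-\frac12},\qquad\partial_\sigma^2r=-\frac{\partial_r^2g}{(\partial_rg)^3}=O(\sigma^{-\frac32}).\qedhere \]
\end{proof}

Choose a smooth real function $\kappa$ with $\kappa(s)+\kappa(-s)=1$ that vanishes for $s\leq-\frac12\min_{\Sp}h$. Put $A_u^+=\kappa A_u$. Then $A_u(s)=A_u^+(s)+A_{-u}^+(-s)$, so that
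\[ D_K(x,t)=2\operatorname{Re}\sum_kb(k/K)\,t^d\,\widehat{A^+_{k/|k|}}(t|k|)e(k\cdot x). \]
Use a smooth dyadic partition of unity to write $A_u^+=\sum_LA_{u,L}$. Here $L=1,2,4,\ldots$ and $\sigma=L/(TK)\les1$. The piece $A_{u,L}$ is supported where $h(u)-s\sim\sigma$ if $L>1$, and where $0\leq h(u)-s\les\sigma$ if $L=1$. There are $O(\log T)$ values of $L$. For each of them, let
\[ c_k(t)=b(k/K)\chi(t/T)\,t^d\,\widehat{A_{u,L}}(t|k|),\qquad u=k/|k|. \]
The Fourier transform of $c_k$ is supported where $|\omega+h(k)|\les K\sigma+T^{-1}\les K\sigma$.

We check \eqref{eqn:coef}. If $L=1$, it follows from $\|A_{u,1}\|_1\les(TK)^{-\frac{d+1}2}$. If $L>1$, we integrate by parts twice and use the Hausdorff--Young inequality and Lemma \ref{lem:slice}. For $q=p$ and $q=\infty$, this gives
\begin{align*}
\|c_k\|_q&\les T^{d-2}K^{-2-\frac1q}\|A_{u,L}''\|_{q'}\les T^{d-2}K^{-2-\frac1q}\sigma^{\frac{d-3}2-\frac1q}\\
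&=(T/L)^{\frac1q}\,T^{\frac{d-1}2}K^{-\frac{d+1}2}L^{\frac{d-3}2}.
\end{align*}
Since $d\leq3$, \eqref{eqn:coef} holds. As $K\leq T^\eps K_1$, Proposition \ref{prop:low} yields \eqref{eqn:goal}. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
Let $\Omega$ be of class $C^\infty_+$. By stationary phase (\cite{Herz}, \cite[\S7.7]{Hor}), for $|\xi|\geq1$,
\[ \widehat{1_\Omega}(\xi)=e(-h(\xi))a(\xi)+e(h(-\xi))\overline{a(-\xi)}, \]
where $a$ is a symbol of order $-\frac{d+1}2$. We insert this in $D_K$, cut off smoothly to $t\sim T$, and expand the amplitude in a Fourier series in $t/T$. The coefficients decay rapidly. It therefore suffices to prove \eqref{eqn:goal} with $D_K$ replaced by
\[ F(x,t)=\chi(t/T)\,T^{\frac{d-1}2}K^{-\frac{d+1}2}\sum_kb(k/K)e(k\cdot x-th(k)), \]
where $b$ is now any normalized bump function supported in $\{|\xi|\sim1\}$. For $K\leq K_1$, this is Proposition \ref{prop:low} with $L=1$.

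Assume that $K\geq K_1$. Let $\sigma=(TK)^{-1}$ and let $\Theta$ be a maximal $\sigma^{1/2}$-separated set. Write $F=\sum_uF_u$ by means of a smooth angular partition of unity. At a fixed time, the planks have thickness $K^{-1}$, width $\ell=(T/K)^{1/2}$ and volume $V=\ell^{d-1}/K$. Note that $V\#\Theta\sim T^{d-1}/K$.

The amplitude $T^{\frac{d-1}2}K^{-\frac{d+1}2}$ is comparable to the reciprocal of the volume of a sector. Hence Poisson summation and integration by parts, as in \cite{SSS}, give
\[ |F_u(x,t)|\les m_u(x,t):=\sum_{n\in\Z^d}(1+\|(x+n,t)\|_u)^{-M}, \]
where we take $M=100d$. These weights satisfy \eqref{eqn:slow}.

\begin{lemma}\label{lem:weights}
If $K\geq K_1$, then
\[ \sup_{\T^d\times I}m\les T^{\frac{d(d-1)}{d+1}}\qquad\text{and}\qquad\sum_u\int m_u^{1+\frac p2}\les\frac{T^d}K. \]
\end{lemma}

\begin{proof}
Let $t\in I$ and $r\geq1$. If $\|(y,t)\|_u\leq r$, then $y$ is within $r\ell$ of $t\nabla h(u)$ and within $r/K$ of the tangent plane to $t\partial\Omega$ at that point. This forces $\dist(y,t\partial\Omega)\les r^2/K$. For a given $y$, it can happen for only $O(r^{d-1})$ points $u\in\Theta$, since the points $t\nabla h(u)$ are $\ges\ell$ apart. Summing over dyadic $r$, we get
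\[ m(x,t)\les\sum_n\big(1+K\dist(x+n,t\partial\Omega)\big)^{-10d}. \]
Hlawka's bound $|D(x,t)|\les t^{\frac{d(d-1)}{d+1}}$ is uniform in $x$ \cite{Hl}. So the number of $n$ with $\dist(x+n,t\partial\Omega)\leq s$ is $O(sT^{d-1}+s^d+T^{\frac{d(d-1)}{d+1}})$. The first claim follows because $K\geq K_1\geq T^{\frac{d-1}{d+1}}$.

For the second claim, let
\[ n_u=\sum_{v\in\Z^d\setminus\{0\}}(1+K|u\cdot v|+|v|/\ell)^{-M}. \]
Comparing each term of $m_u(x,t)$ with the largest one, we see that $m_u\les1+n_u$. Also, $\int m_u\les TV$. Summing first in a coordinate $v_i$ for which $|u_i|\sim1$ gives
\[ n_u\les(1+\ell)^{d-1}. \]
Moving $u$ by $O(\sigma^{1/2})$ changes $K|u\cdot v|$ by $O(|v|/\ell)$. Therefore
\[ \frac1{\#\Theta}\sum_{u\in\Theta}n_u\les\int_{\Sp}n_u\,du\les\sum_{v\neq0}\frac{(1+|v|/\ell)^{2-M}}{K|v|}\les V. \]
Since $\frac p2-1=\frac2{d-1}$, we conclude that
\[ \sum_u\int m_u^{1+\frac p2}\les TV\sum_u(1+n_u)^{\frac p2}\les TV\#\Theta\,\big(1+V(1+\ell)^2\big). \]
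Finally, $K\geq K_1$ implies $\ell\leq T^{\frac1{d^2+1}}$, and so $V(1+\ell)^2\les T^{\frac{d+1}{d^2+1}}/K_1\leq1$.
\end{proof}

By Lemmas \ref{lem:lin} and \ref{lem:weights},
\[ \int_{\T^d}\sup_{t\in I}|F|\,dx\lea K^{\frac1p}\,T^{\frac{d(d-1)}{(d+1)^2}}\Big(\frac{T^d}K\Big)^{\frac1p}=T^{\frac{d(d-1)(d+3)}{2(d+1)^2}}. \]
The last exponent is at most $\theta_d=\frac{d(d-1)(d+1)}{2(d^2+1)}$, because $(d+3)(d^2+1)\leq(d+1)^3$. This proves \eqref{eqn:goal}. \qed

\section{Constructive interference: Proof of Theorem \ref{thm:lower}}\label{sec:lower}
We identify a body with its support function. The bodies of class $C^2_+$ then form the open subset $\mathcal X$ of $C^2(\Sp)$ on which $h>0$ and $D^2h(u)|_{u^\perp}$ is positive definite. Here $h$ is extended by homogeneity. Let $J(u)=\det D^2h(u)|_{u^\perp}$. We shall prove the following.

\begin{prop}\label{prop:perturb}
Let $h_0\in\mathcal X$ be smooth and let $\eps_0>0$. There is $c>0$ with the following property. For arbitrarily large $T$, there is a nonempty open set of $h\in\mathcal X$ with $\|h-h_0\|_{C^2}<\eps_0$ such that
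\[ \sup_{T/2\leq t\leq3T}|D(x,t)|\geq cT^{\theta_d}\qquad\text{for every }x\in\T^d. \]
\end{prop}

Fix $j\in\mathbb N$, and consider the set of $h$ such that for every $x$ there is $t\geq j+1$ with $|D(x,t)|\log t\geq jt^{\theta_d}$. By the proposition, its interior is dense in $\mathcal X$. Baire's theorem then gives Theorem \ref{thm:lower}, and shows that its conclusion holds for a residual set of bodies.

\subsection{Stationary phase for perturbed bodies}
\begin{lemma}\label{lem:sp}
Let $r>0$ be small. Suppose that $h\in\mathcal X$ is smooth, with $h\sim1$ and $D^2h(u)|_{u^\perp}\sim\mathrm{Id}$ on $\Sp$, and with $|D^jh|\les_jr^{2-j}$ there for $j\geq2$. Then, for $u\in\Sp$, $\lambda\geq r^{-5/2}$ and any $N$,
\[ \widehat{1_\Omega}(\lambda u)=\lambda^{-\frac{d+1}2}\Big(e(-\lambda h(u))a(\lambda,u)+e(\lambda h(-u))\overline{a(\lambda,-u)}\Big)+O_N(\lambda^{-N}). \]
Here $|\partial_\lambda^ja|\les_j\lambda^{-j}$ and $a(\lambda,u)=c_dJ(u)^{\frac12}+O(\lambda^{-\frac15})$, where $c_d\neq0$ depends only on $d$. The implicit constants do not depend on $r$.
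\end{lemma}

\begin{proof}
We use the divergence theorem and parametrize $\partial\Omega$ by its normal:
\[ \widehat{1_\Omega}(\lambda u)=\frac i{2\pi\lambda}\int_{\Sp}e(-\lambda u\cdot\nabla h(\nu))\,(u\cdot\nu)J(\nu)\,d\nu. \]
The spherical gradient of $u\cdot\nabla h(\nu)$ is $G(\nu)=D^2h(\nu)u_\nu$, where $u_\nu=u-(u\cdot\nu)\nu$. Thus
\[ |G|\sim|u_\nu|,\qquad|D^jG|\les r^{-j}\max(r,|u_\nu|),\qquad|D^jJ|\les r^{-j}. \]
Cut smoothly at distance $\sim r$ from $\pm u$. On the outer part, each integration by parts gains a factor $(\lambda r^2)^{-1}\leq\lambda^{-1/5}$.

On each inner part, rescale $\nu$ by $r$. We obtain an oscillatory integral with large parameter $\lambda r^2$ whose amplitude and phase have uniformly bounded derivatives. It has a single critical point, and the Hessian there is $\mp D^2h(\pm u)$. The method of stationary phase gives the stated expansion.
\end{proof}

\subsection{The perturbation}
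We may assume that $\eps_0$ is so small that $h\sim1$ and $D^2h(u)|_{u^\perp}\sim\mathrm{Id}$ whenever $\|h-h_0\|_{C^2}<\eps_0$. Fix a nonzero $\beta\in C_0^\infty((1,2))$ with $\beta\geq0$, and let $K$ be a large integer. For such $h$, the weights
\[ w(k)=\beta(h(k)/K)\,J(k/|k|)^{\frac12}|k|^{-\frac{d+1}2} \]
are supported in $\mathcal K=\{k\in\Z^d:K/C_0\leq|k|\leq C_0K\}$. They satisfy
\[ 0\leq w(k)\les K^{-\frac{d+1}2},\qquad\sum_kw(k)\ges K^{\frac{d-1}2}. \]
These constants depend only on $h_0$.

Let $r=K^{-\frac d{d-1}}$ and let $\delta>0$ be small. Call $k\in\mathcal K$ \emph{bad} if $\gcd(k)>\delta^{-1}$, or if $0<\big|\frac k{|k|}-\frac{k'}{|k'|}\big|\leq3\delta r$ for some $k'\in\mathcal K$. Call it \emph{good} otherwise. By Lemma \ref{lem:pairs}, there are $O(\delta^{d-1}K^d)$ bad points. We fix $\delta$, independently of $K$ and $h$, so that
\begin{equation}\label{eqn:bad}
\sum_{k\text{ bad}}w(k)\leq\frac1{10}\sum_kw(k).
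\end{equation}

For large integers $C_1,C_2$ independent of $K$, put
\[ Q=C_1K,\qquad v=(Q^{-1},Q^{-2},\ldots,Q^{-d}),\qquad T_0=C_2K^{-1}r^{-2},\qquad T=Q^dT_0. \]
Then $T\sim K^{\frac{d^2+1}{d-1}}$, so that $(TK)^{\frac{d-1}2}\sim T^{\theta_d}$. Also $T/2\geq r^{-5/2}$.

The set $U$ of directions of good points is $3\delta r$-separated. For $u\in U$, let $k_u$ be the primitive lattice vector in the direction $u$. Then $|k_u|\ges\delta K$. Choose a real number $\alpha_u$ with $|\alpha_u|\leq(T_0|k_u|)^{-1}$ such that
\[ T_0\big(h_0(k_u)+\alpha_u|k_u|\big)-k_u\cdot v\in\Z. \]
Let $\psi$ be a real bump function supported in the unit ball with $\psi(0)=1$. On $\Sp$, define
\[ h=h_0+\sum_{u\in U}\alpha_u\,\psi\Big(\frac{\cdot-u}{\delta r}\Big). \]
The bumps have disjoint supports, so
\[ \|h-h_0\|_{C^2}\les(T_0\delta K)^{-1}(\delta r)^{-2}=C_2^{-1}\delta^{-3}. \]
We fix $C_2$ so that this norm is less than $\eps_0$. The function $h$ satisfies the hypotheses of Lemma \ref{lem:sp}, with constants independent of $K$. Every good $k$ is a positive integer multiple of some $k_u$, and therefore
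\begin{equation}\label{eqn:align}
T_0h(k)\equiv k\cdot v\pmod1\qquad\text{for all good }k.
\end{equation}

\subsection{Proof of Proposition \ref{prop:perturb}}
Let $\eta\in C_0^\infty((-\frac12,\frac12))$ with $\eta(0)=1$, and let $\Phi$ be defined by $\widehat\Phi(\omega)=\beta(\omega/K)$. For $t_0\in[T,2T]$, put
\[ E(x,t_0)=\int D(x,t_0+t)\,\eta(t/T)\Phi(t)\,dt. \]
Since $\|\Phi\|_1\les1$, we have $|E(x,t_0)|\les\sup_{T/2\leq t\leq3T}|D(x,t)|$. The function $E(\cdot,t_0)$ is continuous and has mean zero. We compute its Fourier coefficients by Lemma \ref{lem:sp}.

For $k\neq0$, the first term of the lemma contributes
\[ e(-t_0h(k))\int\widehat{g_k}(\omega)\,\beta\Big(\frac{h(k)-\omega}K\Big)d\omega, \]
where
\[ g_k(t)=(t_0+t)^{\frac{d-1}2}|k|^{-\frac{d+1}2}\,a\big((t_0+t)|k|,\tfrac k{|k|}\big)\,\eta(t/T). \]
The function $g_k$ is a bump at scale $T$ of height $O(T^{\frac{d-1}2}|k|^{-\frac{d+1}2})$. Hence the integral equals
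\[ g_k(0)\beta(h(k)/K)+O_N\Big(T^{\frac{d-1}2}|k|^{-\frac{d+1}2}(TK)^{-1}(1+|k|/K)^{-N}\Big). \]
In the second term of the lemma, $h(k)$ is replaced by $-h(-k)$. Since $\beta$ vanishes on the negative axis, only an error of the same form remains. The remainder in the lemma is negligible. The Fourier series of $E(\cdot,t_0)$ thus converges absolutely, and
\begin{equation}\label{eqn:E}
E(x,t_0)=c_d\,t_0^{\frac{d-1}2}\sum_kw(k)\,e(k\cdot x-t_0h(k))+o\big((TK)^{\frac{d-1}2}\big)
\end{equation}
as $K\to\infty$, uniformly in $x$ and $t_0$.

Let $x\in\T^d$. For an integer $j\geq0$, the $i$-th coordinate of $jv$ modulo $1$ is within $Q^{-1}$ of $j_i/Q$, where $j_i$ is the $i$-th digit of $j$ in base $Q$, counted from the right. So there is $j\in[Q^d,2Q^d)$ such that $x-jv$ is within $O(Q^{-1})$ of $\Z^d$. Take $t_0=jT_0$. By \eqref{eqn:align}, for every good $k$,
\[ \operatorname{Re}\,e(k\cdot x-t_0h(k))=\operatorname{Re}\,e(k\cdot(x-jv))\geq\tfrac12, \]
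provided that $C_1$ is large enough. By \eqref{eqn:bad} and \eqref{eqn:E}, for all large $K$,
\begin{equation}\label{eqn:large}
\max_{Q^d\leq j<2Q^d}|E(x,jT_0)|\ges(TK)^{\frac{d-1}2}\sim T^{\theta_d}\qquad\text{for every }x\in\T^d,
\end{equation}
with constants independent of $K$.

Finally, fix $K$. A small change of $h$ changes only slightly, uniformly in $x$, the times at which the boundedly many relevant points of $x+\Z^d$ enter $t\Omega$. Hence $E(x,jT_0)$ depends continuously on $h$, uniformly in $x$ and $j$. So \eqref{eqn:large} persists, with half the constant, on a neighborhood of $h$ in $\mathcal X$. \qed

\begin{thebibliography}{99}
\bibitem{BD} J. Bourgain and C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. (2) \textbf{182} (2015), 351--389.
\bibitem{CGG} L. Colzani, B. Gariboldi, and G. Gigante, \emph{$L^p$ norms of the lattice point discrepancy}, J. Fourier Anal. Appl. \textbf{25} (2019).
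\bibitem{vdC} J. G. van der Corput, \emph{\"Uber Gitterpunkte in der Ebene}, Math. Ann. \textbf{81} (1920), 1--20.
\bibitem{DORZ} X. Du, Y. Ou, K. Ren, and R. Zhang, \emph{Weighted refined decoupling estimates and application to Falconer distance set problem}, preprint, 2023.
\bibitem{GW} S. Gan and S. Wu, \emph{A weighted decoupling inequality and its applications to the maximal Bochner--Riesz problem}, preprint, 2024.
\bibitem{Guo} J. Guo, \emph{On lattice points in large convex bodies}, Acta Arith. \textbf{151} (2012), 83--108.
\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou, and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.
\bibitem{Har} T. L. J. Harris, \emph{Improved bounds for restricted projection families via weighted Fourier restriction}, Anal. PDE \textbf{15} (2022).
\bibitem{HB} D. R. Heath-Brown, \emph{Lattice points in the sphere}, Number Theory in Progress, Vol. 2, de Gruyter, 1999, 883--892.
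\bibitem{Herz} C. S. Herz, \emph{Fourier transforms related to convex sets}, Ann. of Math. (2) \textbf{75} (1962), 81--92.
\bibitem{Hl} E. Hlawka, \emph{\"Uber Integrale auf konvexen K\"orpern I}, Monatsh. Math. \textbf{54} (1950), 1--36.
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.
\bibitem{Hux} M. N. Huxley, \emph{Exponential sums and lattice points III}, Proc. London Math. Soc. (3) \textbf{87} (2003), 591--609.
\bibitem{Hux4} M. N. Huxley, \emph{A fourth power discrepancy mean}, Monatsh. Math. \textbf{173} (2014), 231--238.
\bibitem{Jar} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. \textbf{24} (1926), 500--518.
\bibitem{Ken} D. G. Kendall, \emph{On the number of lattice points inside a random oval}, Quart. J. Math. Oxford Ser. \textbf{19} (1948), 1--26.
\bibitem{Kim} J. Kim, \emph{Weighted decoupling estimates and the Bochner--Riesz means}, arXiv preprint, June 2024.
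\bibitem{Kim2} J. Kim, \emph{Weighted decoupling with lower-dimensional frequency localization}, arXiv:2605.02246.
\bibitem{LY} X. Li and X. Yang, \emph{An improvement on Gauss's circle problem and Dirichlet's divisor problem}, preprint, 2023.
\bibitem{LR} R. Luc\`a and K. M. Rogers, \emph{Coherence on fractals versus pointwise convergence for the Schr\"odinger equation}, Comm. Math. Phys. \textbf{351} (2017), 341--359.
\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.
\bibitem{Sch} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.
\bibitem{SSS} A. Seeger, C. D. Sogge, and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. (2) \textbf{134} (1991), 231--251.
\end{thebibliography}

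\end{document}
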